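\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\swapnumbers

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\mF}{\mathcal{F}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Isotopy of Heegaard splittings is undecidable]{The isotopy problem for Heegaard splittings is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed, orientable, irreducible 3-manifold in which no algorithm can decide whether two minimal genus Heegaard surfaces are isotopic. Consequently no algorithm lists its Heegaard splittings without repetition, and none computes the stable genus of a pair of them. The classification theorems of Johnson and of Colding, Gabai and Ketover therefore cannot be extended to all 3-manifolds. The proof realizes the word problem of an arbitrary finitely presented group in the orbit of one Heegaard surface under the mapping class group.
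\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact, orientable 3-manifold. The classification problem for Heegaard splittings asks for a procedure that lists the splittings of $M$ of a given genus, with one entry for each isotopy class. The survey~\cite{cgk:survey} traces the question to Alexander's address at the 1932 International Congress. It is easy to enumerate the splittings if repetitions are allowed, and when $M$ is closed, irreducible and atoroidal, Li~\cite{li} constructs a finite list in each genus. (See Johannson~\cite{johannson} for earlier work on Haken manifolds.) What remains is to recognize when two entries are isotopic.

Johnson~\cite{johnson} gave an algorithm for this when $M$ has boundary and admits a partially flat angled ideal triangulation in the sense of Lackenby~\cite{lackenby}. He also computed the \textit{stable genus} of two splittings of such a manifold, that is, the least genus of a common stabilization. His description of isotopies makes sense for every triangulation, but the algorithm requires that there be finitely many normal surfaces of each genus. Colding, Gabai and Ketover~\cite{cgk} later classified the irreducible splittings of closed non-Haken hyperbolic manifolds, and pointed to the classification problem for general compact 3-manifolds as a further goal. One would like to remove the hypotheses on $M$ from these theorems. We show that this is impossible, with or without boundary.

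\begin{Thm}
\label{mainthm1}
Let $G$ be a finitely presented group with generators $a_1,\dots,a_r$. There are a closed, connected, orientable, irreducible 3-manifold $M$, a minimal genus Heegaard surface $\Sigma \subset M$ and diffeomorphisms $\psi_1,\dots,\psi_r$ of $M$ such that for every word $w$,
\[
w(\psi_1,\dots,\psi_r)(\Sigma) \text{ is isotopic to } \Sigma
\iff w(a_1,\dots,a_r) = 1 \text{ in } G.
\]
The same is true for a compact, connected, orientable, irreducible 3-manifold whose boundary is a torus.
\end{Thm}

It makes no difference here whether or not isotopies are required to preserve the sides of $\Sigma$. Taking a group with unsolvable word problem gives our second result.

\begin{Thm}
\label{mainthm2}
There is a closed, orientable, irreducible 3-manifold $M$, of Heegaard genus $g$, for which no algorithm does any of the following:
\begin{enumerate}
\item decide whether two genus $g$ Heegaard surfaces are isotopic;
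\item enumerate a list, finite or infinite, that contains exactly one genus $g$ Heegaard surface from each isotopy class;
\item compute the stable genus of two genus $g$ Heegaard surfaces.
\end{enumerate}
There is also such a manifold with torus boundary.
\end{Thm}

Minimal genus splittings of these manifolds are irreducible, so the classification problem for irreducible splittings, as posed in~\cite{cgk}, is unsolvable as well. Our manifolds contain essential tori. They must, since a manifold with finitely many splittings of genus $g$ has a finite list as in (2). Tori were already known to produce infinite families of splittings, by work of Sakuma and of Bachman and Derby-Talbot; see~\cite{bdt}. We do not settle whether a single algorithm handles all atoroidal manifolds, and our examples say nothing about classification up to homeomorphism.

The manifold $M$ is the union of a Seifert manifold $F \times S^1$ and finitely many \textit{blocks}, each with a splitting of high distance. A Morse function of minimal genus has just enough critical points to cross the blocks, so on $F \times S^1$ it behaves like the pullback of a function on $F$ without critical points. This forces inequalities among the heights at which it crosses the blocks. Two holes in $F$, which we call beads, can be moved around two copies of the 1-skeleton $\Gamma$ of a complex $K$ with $\pi_1(K) = G$. We arrange the inequalities to say that the two beads must stay in a common simplex of $K$. The pairs of loops that they can trace are then the pairs with equal images in $G$. These form the subgroup of $\pi_1(\Gamma) \times \pi_1(\Gamma)$ introduced by Mihailova~\cite{mihailova}.

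After some preliminaries in Section~\ref{morsesect}, we build $M$ in Sections~\ref{seifertsect} and~\ref{blocksect} and construct the required isotopies in Section~\ref{beadsect}. Sections~\ref{sheetsect} through~\ref{statesect} extract combinatorial data from a generic Morse function of minimal genus. Section~\ref{invsect} turns these data into an element of $G$, and both theorems are proved in Section~\ref{proofsect}.

Several of the tools are borrowed. Section~\ref{sheetsect} adapts Johnson's spanning and splitting argument~\cite{johnson:stable}, which is based on the Rubinstein--Scharlemann graphic~\cite{rs}, and its version for subsurfaces due to Johnson, Minsky and Moriah~\cite{jmm}. The blocks are made by Hempel's method~\cite{hempel} together with a disk surgery argument like those of Masur and Schleimer~\cite{ms}; similar examples appear in~\cite{bty}. The handle count in Section~\ref{countsect} is in the spirit of thin position~\cite{st} and of Scharlemann and Schultens' comparison of Heegaard and JSJ structures~\cite{ss}. We prove the versions that we need. No result of~\cite{johnson} or~\cite{cgk} is used.

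\section{Morse functions}
\label{morsesect}

Surfaces are compact and orientable but may be disconnected, and the genus of a surface is the sum of the genera of its components. A curve in a surface is \textit{trivial} if it bounds a disk there and \textit{essential} otherwise, so boundary parallel curves can be essential. To \textit{compress} a surface is to surger it along a disk that meets it exactly in the boundary of the disk. We allow this boundary to be trivial. We write $\chi_-(S)$ for the sum of $\max(0,-\chi)$ over the components of $S$.

We use two classical facts about incompressible surfaces, which we take to have no sphere components. The first is from~\cite[Section 3]{wald}, and for the second see~\cite[Chapter VI]{jaco}.
\begin{itemize}
\item[(W1)] A connected incompressible surface in $P \times [0,1]$ whose boundary, if any, lies in $P \times \{0\}$ is parallel to a subsurface of $P \times \{0\}$. Hence one whose boundary consists of essential curves in $\partial P \times [0,1]$ is either an annulus parallel into $\partial P \times [0,1]$ or a horizontal copy of $P$.
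\item[(W2)] If $F$ is connected, has boundary and has $\chi(F) < 0$, an incompressible surface in $F \times S^1$ bounded by a possibly empty union of fibers is isotopic rel boundary to $\lambda \times S^1$ for a 1-manifold $\lambda \subset F$.
\end{itemize}

Let $f$ be a Morse function on a closed, connected, orientable 3-manifold, with one local minimum and one local maximum. Write $g(f)$ for its number of index-one points. The 0-handle and the 1-handles form the lower handlebody of a Heegaard splitting of genus $g(f)$, and every splitting arises in this way. The following is well known.

\begin{Lem}
\label{morselem}
Two such functions are joined by a path of Morse functions if and only if their Heegaard splittings are related by an isotopy that preserves sides.
\end{Lem}

\begin{proof}
For the forward implication see~\cite[Section 3]{takao}. Conversely, after rearranging critical values and applying an isotopy, we may assume that the two functions agree near a common level $\Sigma$ that separates the critical points of index at most one from the others. For either function, the ascending disks of the index-one points cut the lower handlebody into a ball. Two such systems of disks differ by isotopies and slides, and these are realized by deforming the function and its gradient-like field, keeping the function Morse and fixed near $\Sigma$~\cite{milnor}. So we may assume that the disks coincide and that the functions agree near them. In the remaining ball each function has one critical point. Once the two minimum values are made equal, the functions differ by a diffeomorphism of the ball fixed near its boundary, and this is isotopic to the identity~\cite{cerf}. The upper handlebody is treated in the same way.
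\end{proof}

\section{The Seifert pieces}
\label{seifertsect}

Fix a finite, connected simplicial complex $K$, with at least one edge and a base vertex $o$, such that $\pi_1(K,o) = G$. Let $\Gamma$ be its 1-skeleton. Call two vertices \textit{close} if they are equal or adjacent. After a barycentric subdivision, we may assume that every set of pairwise close vertices spans a simplex.

Let $J$ be the set of \textit{labels} consisting of three symbols $\bot$, $\top$, $*$, two symbols $e_1, e_2$ for each edge $e$ of $K$, and four symbols $v_1, \hat v_1, v_2, \hat v_2$ for each vertex $v$. Let $\prec$ be the partial order on $J \setminus \{*\}$ generated by
\[
\bot \prec e_1 \prec v_1 \prec \hat v_1 \prec \top, \qquad
\bot \prec \hat v_2 \prec v_2 \prec e_2 \prec \top
\]
whenever $v$ is an endpoint of $e$, and by
\begin{equation}
\label{closeeq}
\hat v_1 \prec \hat w_2 \quad \text{whenever $v$ and $w$ are not close.}
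\end{equation}

We define a directed graph $R$ whose vertices carry labels. It has the following components.
\begin{itemize}
\item The graph $R_1$ is the barycentric subdivision of $\Gamma$, with edges $e_1 \to v_1$, together with a leaf $\bot \to e_1$ for each $e$ and a leaf $v_1 \to \hat v_1$ for each $v$. (The leaves labeled $\bot$ are distinct vertices.)
\item The graph $R_2$ is the same with all directions reversed. Its edges are $\hat v_2 \to v_2$, $v_2 \to e_2$ and $e_2 \to \top$.
\item For every chain $a \prec b \prec c$ there is a separate path $a \to b \to c$.
\end{itemize}
A vertex of valence one is a \textit{source} or a \textit{sink}, and we call it \textit{passive}. The other vertices are \textit{active}. If $c$ is active, write its valence as $n_c + 1$.

For each active vertex $c$ take a sphere with $n_c + 2$ holes, the \textit{model tile} of $c$. One of its boundary circles is assigned to $c$ itself and the others to the edges at $c$. Glue the model tiles along the circles of the edges that join active vertices, to form an oriented surface $F^\circ$. Every edge of $R$ now has a circle in $F^\circ$. The boundary circles of $F^\circ$ correspond to the vertices of $R$, and we transfer to them the labels and the terms source, sink, passive and active. Let $F_i^\circ$ be the component that comes from $R_i$.

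Cap each boundary circle $c$ with a disk $\{|z| \le 1\}$ to obtain a closed surface $\bar F$. Let $h_c$ be $\re z^{n_c}$, $|z|^2$ or $-|z|^2$ according as $c$ is active, a source or a sink. There is a smooth function $\rho$ on $\bar F$ whose directed Reeb graph is $R$, which equals $h_c$ plus a constant near the cap of $c$, and which has no critical points outside the caps. Indeed, each active vertex $c$ has one edge on one side and $n_c$ edges on the other, and we take the level curve through the center of its cap to be a planar flower with $n_c$ petals.

A \textit{bead} is a small parameterized disk $\{|z| \le 1\}$ in the interior of $F^\circ$, compatible with the orientation, near which $\rho$ is an increasing affine function of $\re z$. For $i = 1,2$, fix a bead $\beta_i$ over the edge between $o_i$ and $\hat o_i$. Let $F$ be $F^\circ$ with the interiors of $\beta_1$ and $\beta_2$ removed. The two new boundary circles are declared active, with label $*$, $n_c = 1$ and $h_c = \re z$. Then
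\begin{equation}
\label{chieq}
\chi(F) = -\sum_{c \text{ active}} n_c .
\end{equation}
Put $N = F \times S^1$ and $T = \partial N$.

\section{The blocks}
\label{blocksect}

For $j \in J$, let $T_j$ be the union of the tori $c \times S^1$ with $c$ labeled $j$. Let $T_j^-$ and $T_j^+$ be the parts of $T_j$ where $h_c \le 0$ and $h_c \ge 0$. Thus $T_j^-$ contains the sink tori, $T_j^+$ contains the source tori, and each contains $n_c$ vertical annuli in the torus over an active circle $c$.

Form a connected, oriented manifold $V_j^\pm$ from $T_j^\pm \times [0,1]$ by attaching 1-handles to $T_j^\pm \times \{1\}$. The sets $T_\bot^-$ and $T_\top^+$ are empty, and in these two cases we start from a ball. Choose the numbers of handles so that the closures of $\partial V_j^\pm \setminus (T_j^\pm \times \{0\})$ have the same genus, at least three. These two surfaces have the same boundary. Glue them by an orientation reversing map that is the identity on the boundary, and call the resulting surface $P_j$. We obtain a \textit{block} $X_j = V_j^- \cup_{P_j} V_j^+$ with boundary $T_j$. Define $M$ and $g$ by
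\[
M = N \cup \bigcup_{j \in J} X_j, \qquad 2g - 2 = \sum_{j \in J} |\chi(P_j)| .
\]
The manifold $M$ is closed, connected and oriented. Note that $g$ does not depend on the gluing maps, which we now choose.

We drop the subscript $j$. Let $H$ be the closed surface made of $P$ and the annuli of $T^-$, pushed into the interior of $X$. It splits $X$ into compression bodies $W^- \cong V^-$ and $W^+$, the latter being the union of $V^+$ with a collar of the active tori. A \textit{meridian} of $W^\pm$ is an essential curve in $H$ that bounds a disk in $W^\pm$. The \textit{projection} of a multicurve in $H$ is the set of essential arcs and essential non-peripheral curves in which it meets $P$, after it is put in minimal position with $\partial P$. We measure distances in the arc and curve graph of $P$. The cores of the annuli $H \setminus P$ are non-trivial in $\pi_1(W^\pm)$, so every meridian has non-empty projection. Let $\mM^\pm$ be the union of the projections of the meridians of $W^\pm$, and let $d(X)$ be the distance from $\mM^-$ to $\mM^+$.

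\begin{Lem}
\label{distlem}
The gluing map can be chosen to make $d(X)$ arbitrarily large.
\end{Lem}

\begin{proof}
Let $\mD^\pm$ be the set of meridians of $W^\pm$ that lie in $P$. They bound disks in $V^\pm$. We first show that every point of $\mM^\pm$ is within distance three of $\mD^\pm$.

Let $\Delta$ be a meridian disk whose boundary meets $P$ minimally, in arcs $\alpha_1,\dots,\alpha_m$ listed in cyclic order. Among the meridian disks on the same side with boundary in $P$, choose $D$ to meet $\Delta$ minimally. Then $D \cap \Delta$ consists of chords of $\Delta$. No chord has both ends on one $\alpha_i$, since surgery on $D$ along an outermost such chord would reduce the intersection. As the chords do not cross, there is an $i$ such that every chord leaving $\alpha_i$ ends on $\alpha_{i \pm 1}$. Surger $\Delta$ repeatedly along outermost subdisks of $D$, keeping the half that contains $\alpha_i$, for as long as the chord in question misses $\alpha_i$. If we run out of chords then $\alpha_i$ misses $\partial D$. Otherwise the next surgery cuts off a disk $\Delta'$, disjoint from $\alpha_i$, whose boundary crosses $H \setminus P$ exactly once, in an annulus $A$. The frontier of a neighborhood of $\Delta' \cup A$ is a meridian disk disjoint from $\Delta'$ with boundary in $P$. In both cases $\alpha_i$ is within distance two of $\mD^\pm$, and the claim follows.

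Next we show that $\mD^\pm$ is not dense in the space $PML(P)$ of projective measured laminations. Cut $V^\pm$ along meridian disks into balls with three scars and copies of the components of $T^\pm \times [0,1]$ with one scar. A curve in $\mD^\pm$ either misses these disks or contains a wave, coming from an outermost subdisk of the disk that it bounds. A wave cannot lie in a product piece, because an essential arc there closes up to a non-trivial loop in the piece. A wave in a ball makes the intersection number with one scar exceed the sum of those with the other two. So $\mD^\pm$ misses the non-empty open set on which all the intersection numbers are positive and satisfy the strict triangle inequalities in each ball.

The mapping classes fixing $\partial P$ act on $PML(P)$ with dense orbits~\cite{flp}. We can therefore choose a pseudo-Anosov class $\theta$ whose attracting lamination $\mu$ is outside the closure of $\mD^-$, and then an initial gluing for which its repelling lamination is outside the closure of $\mD^+$. Suppose that for infinitely many $k$ there is a path $c_k^0,\dots,c_k^m$ of fixed length in the curve graph from $\theta^k(\mD^+)$ to $\mD^-$. Then $c_k^0 \to \mu$. The only projective lamination having zero intersection number with $\mu$ is $\mu$, so by induction $c_k^i \to \mu$ for every $i$. For $i = m$ this is a contradiction. Thus the distance from $\theta^k(\mD^+)$ to $\mD^-$ tends to infinity in the curve graph, and hence in the quasi-isometric arc and curve graph. Reglue by $\theta^k$.
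\end{proof}

From now on we assume that $d(X_j) \ge 6g + 7$ for every $j$. Each $H$ is then strongly irreducible, so each block is irreducible and has incompressible boundary~\cite{haken, cg}. It follows that $M$ is irreducible and that $T$ is incompressible.

Identify a collar of each torus $c \times S^1$ in $X_j$ with the product of $S^1$ and the rim of the cap of $c$. The handle structures on $V_j^\pm$ let us extend the functions $h_c$ to a Morse function $\varphi_j$ on $X_j$, with distinct critical values and $\varphi_j^{-1}(0) = P_j$. It has an index-one point for each 1-handle of $V_j^-$ and an index-two point for each 1-handle of $V_j^+$. The only other critical points are one minimum in $X_\bot$ and one maximum in $X_\top$. Since $\chi(V_j^-) = \chi(P_j)/2$, there are $g$ index-one points in all.

\begin{Def}
Let $\mF$ be the space of Morse functions $f$ on $M$ with one local minimum, one local maximum and $g(f) \le g$.
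\end{Def}

\section{Moving the beads}
\label{beadsect}

Fix a small $\epsilon > 0$. A \textit{configuration} consists of \textit{heights} $x_j \in \mathbf{R}$ for $j \in J$, with $x_* = 0$, a bead $b_i$ in each $F_i^\circ$, and a smooth function $\bar f$ on $\bar F$ such that
\begin{itemize}
\item over each edge of $R$, $\bar f$ is a function of $\rho$ with positive derivative;
\item $\bar f = x_j + \epsilon h_c$ near the cap of each circle $c$ labeled $j$;
\item $\bar f = \epsilon \re z$ near each $b_i$.
\end{itemize}
If $b_i = \beta_i$ for both $i$, we obtain a function $f \in \mF$ by pulling $\bar f$ back to $N$ and setting $f = x_j + \epsilon \varphi_j$ on $X_j$.

Suppose we have a loop of configurations based at such a configuration. Extend the motion of the beads to an isotopy $\kappa_t$ of $\bar F$ that is fixed near the caps. The functions $\bar f_t \circ \kappa_t$ give a path in $\mF$ from $f$ to $f \circ \kappa$, where $\kappa$ is $\kappa_1 \times \mathrm{id}$ on $N$ and the identity on the blocks. Beads are always aligned with the gradient of $\rho$, so the isotopy class of $\kappa$ depends only on the homotopy classes in $F^\circ$ of the loops traced by their centers.

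Reparameterizing over the edges of $R$ lets us vary the heights freely as long as they increase along edges (and $\epsilon$ is small). A bead can move about in the annulus over an edge $a \to b$ while $x_a < 0 < x_b$. When the height of an active vertex rises through zero, a bead over an outgoing edge can be carried across a petal to any incoming edge, and the reverse is possible when the height falls through zero.

For close vertices $v, w$, fix a \textit{rest configuration} $(v,w)$ as follows. The bead $b_1$ is in a chosen position over the edge $v_1 \to \hat v_1$, and $b_2$ is in a chosen position over $\hat w_2 \to w_2$. Each position depends only on the one vertex, and for the vertex $o$ it is $\beta_i$. The heights are $x_\bot = -7$, $x_\top = 7$ and
\[
x_{e_1} = -6, \quad x_{y_1} = -5, \quad x_{\hat y_1} = -4, \qquad
x_{\hat y_2} = 4, \quad x_{y_2} = 5, \quad x_{e_2} = 6
\]
for all edges $e$ and vertices $y$, except that $x_{\hat v_1} = 3$ and $x_{\hat w_2} = -3$.

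Let $e$ be an edge from $v$ to $v'$, with both ends close to $w$. Starting from $(v,w)$, raise the height of $\hat v'_1$ to $3$, then those of $v'_1$ and $v_1$ to $2$, and then that of $e_1$ to $1$. Carry $b_1$ first to the edge $e_1 \to v_1$ and then to the edge $\bot \to e_1$. The heights are now symmetric in $v$ and $v'$, so running the corresponding process for $v'$ backwards takes us to $(v',w)$. The heights respect $\prec$ throughout, because an inequality $x_{\hat y_1} < x_{\hat y'_2}$ can fail only when $y \in \{v,v'\}$ and $y' = w$. In the same way we can move $b_2$ along any edge whose ends are both close to $v$.

We use the same path for $b_i$ every time it moves along a given edge. This defines a map $\Gamma \to F_i^\circ$ whose composition with $F_i^\circ \to R_i$ is homotopic to the inclusion. For $\omega \in \pi_1(\Gamma,o)$, let $\Psi_\omega$ be the inverse of the diffeomorphism $\kappa$ obtained by pushing $\beta_1$ around the image of $\omega$, aligned with the gradient of $\rho$, while $\beta_2$ stays fixed. Then $\omega \mapsto \Psi_\omega$ is a homomorphism to the mapping class group of $M$.

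Let $f_0 \in \mF$ be the function given by $(o,o)$, with the heights perturbed to be distinct. We take $\epsilon$ so small that the intervals $f_0(X_j)$ are disjoint. Let $\Sigma$ be the Heegaard surface of $f_0$.

\begin{Lem}
\label{isotopylem}
If $\omega$ is trivial in $G$, then $f_0$ and $f_0 \circ \Psi_\omega^{-1}$ are joined by a path in $\mF$ that is constant on $X_\top$. In particular, $\Psi_\omega(\Sigma)$ is isotopic to $\Sigma$, preserving sides.
\end{Lem}

\begin{proof}
The elements for which such a path exists form a subgroup. The kernel of $\pi_1(\Gamma) \to G$ is generated by the loops that follow an edge path, go around a triangle of $K$, and return along the same path. Given such a loop, move both beads along the path, taking turns. Move $b_1$ around the triangle while $b_2$ waits at its corner, and bring both beads back. In this loop of configurations $b_1$ traces the given loop and $b_2$ traces a null-homotopic one.
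\end{proof}

The next five sections prove the converse.

\section{Sheets}
\label{sheetsect}

In each block choose a sweep-out $H_u$, $0 < u < 1$, by surfaces parallel to $H$, running from a spine of $W^-$ to a spine of $W^+$. We arrange that for $u$ near $1/2$, the surface $H_u$ agrees with $\varphi_j^{-1}(u - 1/2)$ outside a collar of $\partial X_j$.

\begin{Def}
A \textit{sheet} of $X_j$ is a subsurface of some $H_u$ that is isotopic in $H_u$ to $P_j$ or, if $P_j$ is closed, to the complement of an open disk in $P_j$.
\end{Def}

A sheet carries $\pi_1(X_j)$, so it does not lie in a ball. The complement in $M$ of a disjoint union of sheets is therefore irreducible.

\begin{Lem}
\label{avoidlem}
Let $S \subset M$ be a closed surface of genus at most $2g$, in general position with respect to the sweep-out of $X_j$ for $u_0 \le u \le u_1$. Suppose $S$ misses a meridian of $W^-$ in $H_{u_0}$ and a meridian of $W^+$ in $H_{u_1}$. Then $S$ misses a sheet in some $H_u$ with $u_0 \le u \le u_1$.
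\end{Lem}

\begin{proof}
A sheet has boundary, so it can be pushed off trivial curves. Thus if the conclusion fails, $S \cap H_u$ has non-empty projection for every regular $u$. Let $\delta(u)$ be the distance from this projection to $\mM^-$, and write $d = d(X_j)$. We have $\delta(u_0) \le 1$ and $\delta(u_1) \ge d-1$. The curves just before and just after a tangency can be made disjoint in $H$, so $\delta$ changes in steps of at most one. Choose regular values $a < b$ with $\delta(a) = 1$, $\delta(b) = d-2$ and $1 \le \delta \le d-2$ between them.

For regular $u \in [a,b]$, no curve of $S \cap H_u$ is a meridian. It follows that every curve of $S \cap H_u$ that is trivial in $S$ is trivial in $H_u$: since $T$ is incompressible, a counterexample innermost in $S$ would be a meridian.

For each $i$ with $3 \le i \le d-4$, choose a level in $(a,b)$ with $\delta = i$ and a curve $c_i$ of $S$ at that level whose projection is at distance $i$ from $\mM^-$. These are more than $6g$ disjoint essential curves in $S$, so two of them, $c_i$ and $c_{i'}$, cobound an annulus in $S$. Follow this annulus from $c_i$ to the first core curve that lies in $H_a \cup H_b$, or to $c_{i'}$ if there is none, and call the curve reached $c'$. The other curves in which this subannulus meets $H_a \cup H_b$ are trivial in $S$, hence in $H$. So $c_i$ is homotopic to $c'$ in $H \times [a,b]$, and the projection of $c'$ is at distance $i$ from $\mM^-$. But that distance is $i'$, at most $2$, or at least $d-2$, which is a contradiction.
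\end{proof}

\begin{Def}
For $f \in \mF$, let $I_j(f)$ be the set of $s$ such that $f < s$ on some sheet of $X_j$ and $f > s$ on another. It is an open interval. We say that $f$ \textit{spans} if $I_j(f)$ is non-empty for every $j$.
\end{Def}

\begin{Lem}
\label{spanlem}
The spanning functions are open and dense in $\mF$. A path in $\mF$ whose endpoints span can be perturbed, rel endpoints, to a path of spanning functions.
\end{Lem}

\begin{proof}
Openness is clear. By multijet transversality, a generic function $f$, and every function $f$ in a generic path, has the following two properties in each block. It is not constant on any edge of a spine, and every set $H_u \cap f^{-1}(s)$ is a finite graph with at most three singular points, each of valence at most four. (The restrictions of a path to the surfaces $H_u$ form a two-parameter family. Generically the critical points on one level have types $A_1$, $A_2$ or $A_3$, with Milnor numbers adding up to at most three.) It suffices to show that such an $f$ spans.

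Let $s_0$ be the infimum of the $s$ for which $f < s$ on some sheet of $X_j$. We must find a sheet on which $f > s_0$. By the first property, for some $u_0$ near $0$ and $u_1$ near $1$ there are meridians of $W^-$ in $H_{u_0}$ and of $W^+$ in $H_{u_1}$ that miss $f^{-1}(s_0)$. For small $\eta > 0$, take regular values in $(s_0 - \eta, s_0)$ and $(s_0, s_0+\eta)$. The union of the two level surfaces has genus at most $2g$, and after a slight perturbation Lemma~\ref{avoidlem} applies to it. We obtain a sheet, at a level in $[u_0,u_1]$, on which $f < s_0$, $f > s_0$ or $|f - s_0| < \eta$.

The first possibility contradicts the definition of $s_0$. Suppose the third occurs for a sequence $\eta \to 0$, and let the levels of the sheets accumulate at $u$. Then, viewed in $H$, one of the sheets lies in a regular neighborhood of $H_u \cap f^{-1}(s_0)$. Each component of this graph has first Betti number at most four, whereas a sheet has genus at least three. So the second possibility occurs.
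\end{proof}

\section{Counting handles}
\label{countsect}

A \textit{piece} is a block or a component of $N$. Let $Y$ be a piece and let $S$ be a closed surface transverse to $T$. Form an abstract surface from $S \cap Y$ by capping off the boundary curves that are trivial in $T$, and let $\|S\|_Y$ be $\chi_-$ of this \textit{capped surface}. Since $T$ is incompressible, the capped surface has no disk components. Hence compressing $S$ in the interior of $Y$ does not increase $\|S\|_Y$.

The point of the next lemma is that a different level may be used in each piece.

\begin{Lem}
\label{countlem}
Let $f \in \mF$, and for each piece $Y$ let $S_Y$ be a regular level of $f$ transverse to $T$. Then $\sum_Y \|S_Y\|_Y \le 2g(f) - 2$.
\end{Lem}

\begin{proof}
After a perturbation, $f|_T$ is Morse, $f$ has no critical points on $T$, and all the critical values of $f$ and $f|_T$ are distinct. Assign each critical point of $f$ to the piece containing it, and each critical point of $f|_T$ to the piece into which the gradient of $f$ points.

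A saddle of $f|_T$ lies in a pair of pants in $T$ bounded by level curves. Because $T$ consists of tori, either none or two of these three curves are essential. So, as the level rises, one of the following happens:
\begin{itemize}
\item[(a)] two curves, at least one of them trivial, merge;
\item[(b)] a trivial curve splits into two essential curves;
\item[(c)] a curve splits into two, at least one of them trivial;
\item[(d)] two essential curves merge into a trivial curve.
\end{itemize}
A \textit{birth} is a local minimum of $f$ or of $f|_T$. A \textit{join} is an index-one point of $f$ or a saddle of type (a) or (b). Consider the number of trivial level curves in $T$ at which $f$ decreases into the disk that the curve bounds. It goes up by one at a minimum of $f|_T$, goes down by one at a saddle of type (a) or (b), and is otherwise unchanged. It starts and ends at zero. Therefore the number of joins minus the number of births is $g(f) - 1$.

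Now fix $Y$ and follow the capped surface of $f^{-1}(s) \cap Y$ as $s$ increases. A birth assigned to $Y$ adds a sphere. Any other local extremum removes a sphere or has no effect. An index-one point in $Y$ adds a tube, and an index-two point compresses. At a saddle on $\partial Y$ that is assigned to $Y$, the surface $f^{-1}(s) \cap Y$ gains a copy of the pair of pants, attached along its lower curves. At one that is not, it loses a copy that was attached along its upper curves. The effect on the capped surface is as follows.
\begin{center}
\smallskip
\begin{tabular}{c|l|l}
 & assigned to $Y$ & not assigned to $Y$ \\ \hline
(a) & add a tube & none \\
(b) & tube to a new annulus & cut along a curve essential in $M$ \\
(c) & none & compress \\
(d) & glue two boundary curves & compress, then delete an annulus
\end{tabular}
\smallskip
\end{center}
Thus $\chi_-$ increases only at joins assigned to $Y$. It increases by at most two at each, and not at all if the tube has a foot on a sphere.

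Call a component of $Y \cap \{f \le s\}$ \textit{spherical} if all the capped level components that it contains are spheres. Each birth assigned to $Y$ creates a spherical component. By the list above, the number of spherical components can drop only at a join whose tube has a foot on a sphere, and then only by one. In the end there are none, because $Y$ is connected and some level curve on the tori $\partial Y$ is essential. So at least as many joins have a foot on a sphere as there are births. Hence $\|S_Y\|_Y$ is at most twice the difference between the numbers of joins and births assigned to $Y$. Now sum over $Y$.
\end{proof}

\begin{Def}
A closed surface in $M$ is \textit{lean} if every surface $S$ that is isotopic to it and transverse to $T$ satisfies $\|S\|_{X_j} \le |\chi(P_j)|$ for each $j$, and $\|S\|_Y = 0$ for each component $Y$ of $N$.
\end{Def}

\begin{Lem}
\label{leanlem}
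Every $f \in \mF$ has $g(f) = g$, and its regular levels are lean. A surface obtained by compressing a lean surface is lean.
\end{Lem}

\begin{proof}
Let $S$ be transverse to $T$ and isotopic to a regular level of $f$. Composing $f$ with an isotopy, we may assume $S$ is a level. After perturbing $f$ and $S$ together, we may also assume that $f$ spans.

For each $j$, let $S_j$ be a regular level, transverse to $T$, at a value in $I_j(f)$. It separates two sheets, which are the ends of a product $\Pi \cong P_j \times [0,1]$ in the interior of $X_j$. (If $P_j$ is closed, first complete the sheets with disks and compress $S_j$ off these disks.) Compress $S_j$ along disks in $\partial P_j \times [0,1]$ and in $\Pi$ until, apart from spheres, it meets $\Pi$ in an incompressible surface with essential boundary. It still separates the ends, so by (W1) it contains a horizontal copy of $P_j$. The boundary curves of this copy are essential in $M$, so $\|S_j\|_{X_j} \ge |\chi(P_j)|$.

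These lower bounds add up to $2g-2$, so Lemma~\ref{countlem} gives $g(f) = g$. Applying the lemma with $S$ in any one piece and with $S_j$ in each of the other blocks shows that $S$ satisfies the required bounds.

Finally, let $S'$ be a compression of a lean surface $S$, in any position transverse to $T$. Then $S$ is isotopic to the result of adding a thin tube to $S'$ along an arc transverse to $T$. If the arc misses $T$, the capped surfaces of $S'$ come from those of $S$ by a compression. If it meets $T$, the capped surfaces of $S$ are those of $S'$ together with spheres. In both cases $\|S'\|_Y \le \|S\|_Y$ for all $Y$.
\end{proof}

\section{Compressing level surfaces}
\label{compsect}

Let $\bQ$ be a union of sheets, one from each block, and let $E$ be its exterior in $M$. By the construction of the blocks, $E$ is a collar neighborhood of $N$ with 1-handles attached. A closed incompressible surface in $E$ can therefore be isotoped into $N$, and by (W2) it is isotopic to $\gamma \times S^1$ for a union $\gamma$ of disjoint essential curves in $F$. The multicurve $\gamma$ is unique up to isotopy, because the fundamental groups of the components of $N$ are free factors of $\pi_1(E)$.

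In general, the outcome of compressing a surface as far as possible depends on the disks that are used. For lean surfaces it does not.

\begin{Lem}
\label{uniquelem}
Let $S$ be a lean surface disjoint from $\bQ$. All incompressible surfaces obtained from $S$ by compressing in $E$ and discarding spheres determine the same multicurve $\gamma(S,\bQ)$.
\end{Lem}

\begin{proof}
A \textit{cut system} is a finite union $D$ of disjoint disks that cuts $E$ into balls and a submanifold $N_D$ isotopic to $N$. Since $N$ is irreducible and has incompressible boundary, adding disjoint disks to a cut system gives a cut system. Any two cut systems are joined by a sequence of cut systems in which consecutive terms are disjoint. To see this, surger the first along an innermost or outermost subdisk of the second, and replace the surgered disk by the disk or disks that result. This gives a cut system that is disjoint from the first and has fewer intersections with the second.

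For $D$ transverse to $S$, let $S_D$ be the result of compressing $S$ along all the curves of $S \cap D$, innermost ones first. Every curve of $S \cap \partial N_D$ is trivial in $\partial N_D$. Because $S$ is lean, the components of $S_D$ in $N_D$ are spheres and tori. The other components lie in balls. Let $\tau(S,D)$ be the collection of isotopy classes, with multiplicity, of the components of $S_D$ that are incompressible tori in $E$.

Further compressions of $S_D$ do not change this collection. Indeed, an incompressible torus can be compressed only along a trivial curve, which gives an isotopic torus and a sphere, and the other components cannot give rise to incompressible tori. So for disjoint cut systems we have $\tau(S,D) = \tau(S, D \cup D') = \tau(S,D')$. It follows that $\tau(S) = \tau(S,D)$ is independent of $D$, and hence is invariant under isotopy of $S$ in $E$.

Let $S'$ be a compression of $S$ in $E$. It is lean, and we may regard $S$ as $S'$ with a thin tube added along an arc transverse to $D$. If the arc misses $D$, then $S'_D$ is a compression of $S_D$. If it meets $D$, then $S_D$ and $S'_D$ have the same components up to isotopy and spheres. So $\tau(S') = \tau(S)$. If $S'$ is incompressible, then it is a union of tori and $\tau(S')$ is its collection of components. This proves the lemma.
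\end{proof}

Next we see how $\gamma(S,\bQ)$ depends on the sheets.

\begin{Lem}
\label{crosslem}
Let $S$ be a regular level of a function in $\mF$. Let $\bQ'$ consist of one sheet from each block other than $X_j$, and let $Q_1,\dots,Q_m$ be sheets of $X_j$ at levels $u_1 < \dots < u_m$. Suppose that $S$ misses all these sheets, and put $\gamma_i = \gamma(S, \bQ' \cup Q_i)$.
\begin{enumerate}
\item There is at most one $i$ for which $Q_i$ and $Q_{i+1}$ are on opposite sides of $S$.
\item If there is none, then all the $\gamma_i$ are isotopic.
\item Suppose that $m = 2$, with $Q_1$ below $S$ and $Q_2$ above it. Then there is a properly embedded 1-manifold $\lambda$ dividing $F$ into a lower and an upper side, with $\partial \lambda \times S^1 = \partial P_j$. The set $T_j^-$ lies over the lower side, $T_j^+$ lies over the upper side, and every other $T_k$ is on the same side as the sheet of $X_k$. The surfaces $\gamma_2 \times S^1$ and $\gamma_1 \times S^1$ are obtained from $(\lambda \times S^1) \cup T_j^-$ and $(\lambda \times S^1) \cup T_j^+$, respectively, by pushing into the interior of $N$ and deleting compressible tori.
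\end{enumerate}
\end{Lem}

\begin{proof}
Compress $S$ in the complement of all the sheets, discarding spheres, until it is a surface $S'$ that is incompressible there. This surface is lean. It inherits a lower and an upper side, and each sheet stays on its original side. If $P_k$ is closed, complete the sheets of $X_k$ with disks and isotope $S'$ off these disks.

By an isotopy supported in the interiors of the blocks, move the sheets to levels near $1/2$, keeping their order, and straighten them. After absorbing a collar of each block into $N$, we may then assume that the sheet in $X_k$ is $P_k$ for $k \neq j$, and that the $Q_i$ are parallel, properly embedded copies of $P_j$. The sheets cut the blocks into the manifolds $V_k^\pm$ and products $P_j \times [0,1]$.

Isotope $S'$ in the complement of the sheets so that it meets $T$ in essential curves. It then meets each of these regions in an incompressible surface. A component in $V_k^\pm$ can be moved off the cocores of the 1-handles, so it is parallel into $T_k^\pm$ by (W1). A component in a product is horizontal or is parallel into $T_j$. Push all the boundary parallel components into $N$. Now $S'$ meets the blocks only in horizontal copies of $P_j$ lying between the $Q_i$. Since $S'$ is lean, there is at most one copy. This proves (1).

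By (W2) we may assume that $S' \cap N = \lambda \times S^1$. In case (2) there is no horizontal copy, so $S'$ is a union of incompressible vertical tori, and $\gamma_i = \lambda$ for each $i$ by Lemma~\ref{uniquelem}. In case (3) there is one copy. If we forget $Q_1$, we can compress it along the cocores in $V_j^-$ until it is parallel to $T_j^-$. The result is a union of vertical tori, and those over trivial curves compress away. By Lemma~\ref{uniquelem}, what remains is $\gamma_2 \times S^1$. The argument for $\gamma_1$ is the same.
\end{proof}

Let $s \in I_j(f)$. By (1), applied at a nearby regular value, either every sheet on which $f < s$ comes before every sheet on which $f > s$ in the sweep-out of $X_j$, or the reverse holds. We call this sign \textit{positive} in the first case and \textit{negative} in the second. It is detected by any one pair of sheets, so it is locally constant in $(f,s)$. Hence it is independent of $s \in I_j(f)$ and is constant along paths of spanning functions. We say that $f$ \textit{spans positively} if it spans and the sign is positive for every $j$. By our choice of sweep-outs, $f_0$ spans positively.

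\section{States}
\label{statesect}

Let $f \in \mF$ and $B \subset J$. A \textit{witness} for $B$ is a regular value $s$ and a union $\bQ$ of sheets, one from each block, such that $f < s$ on the sheets with labels in $B$ and $f > s$ on the others.

\begin{Lem}
\label{witnesslem}
If $(s,\bQ)$ is a witness for $B$, then $\gamma(f^{-1}(s),\bQ)$ depends only on $f$ and $B$.
\end{Lem}

\begin{proof}
For fixed $s$, we can change the sheets one at a time by Lemma~\ref{crosslem}(2). (Two sheets in the same level can both be compared with a third in a nearby level.) Given witnesses at values $s < s'$, take the lower sheets from the first and the upper sheets from the second. These miss $f^{-1}[s,s']$. After a perturbation that separates the critical values, the levels in this interval change by compressions, inverses of compressions, and addition or removal of spheres, all in the complement of the sheets. Now apply Lemma~\ref{uniquelem}.
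\end{proof}

This multicurve has a lower side $A(B) \subset F$, which contains exactly those boundary circles whose labels are in $B$. Using values of $s$ outside the range of $f$, we see that $A(\emptyset) = \emptyset$ and $A(J) = F$.

Fix a hyperbolic metric on $F$ with geodesic boundary.

\begin{Def}
A \textit{state} is a linear order $<$ on $J$ and a decomposition of $F$ along disjoint simple closed geodesics into \textit{tiles}, each with a label in $J$, satisfying the conditions below. The \textit{neighbors} of a tile are the adjacent tiles and the passive circles that it contains.
\begin{itemize}
\item[(S1)] Each tile contains at least one active circle. Its active circles have the same label as the tile, and its Euler characteristic is minus the sum of their numbers $n_c$.
\item[(S2)] The labels on the two sides of a decomposing curve are different.
\item[(S3)] The label of a tile is greater than that of each source it contains and less than that of each sink it contains.
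\item[(S4)] Each tile has a neighbor with a smaller label and a neighbor with a larger label.
\end{itemize}
Two states differ by an \textit{exchange} if their orders differ by transposing two consecutive labels, and the tiles with all other labels are the same.
\end{Def}

\begin{Lem}
\label{statelem}
Suppose $f$ spans positively. Choose distinct regular values $s_j \in I_j(f)$ and use them to order $J$. There is a unique state with this order such that, for every initial segment $B$, the union of the tiles with labels in $B$ agrees with $A(B)$ up to isotopy and collars of passive circles.
\end{Lem}

We call any state obtained in this way a \textit{state of $f$}.

\begin{proof}
Let $B$ be the set of labels before $j$, and let $B' = B \cup \{j\}$. Both have witnesses at the value $s_j$, and we apply Lemma~\ref{crosslem}(3) there. The 1-manifold $\lambda$ contains $n(j)$ arcs, where $n(j)$ is the sum of $n_c$ over the active circles labeled $j$. Let $Z_j$ be a regular neighborhood of these arcs and circles, so that $\chi(Z_j) = -n(j)$. Let $C_j$ be a collar of the passive circles labeled $j$. Let $L$ be the closure of the part of the lower side of $\lambda$ outside $Z_j \cup C_j$. According to the lemma, $A(B)$ and $A(B')$ come from $L$ and $L \cup Z_j \cup C_j$ by erasing trivial boundary curves. Therefore
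\[
A(B') = A(B) \cup \hat Z_j \cup C_j ,
\]
where $\hat Z_j$ is the union of $Z_j$ with the disks bounded by its trivial boundary curves, and the three subsurfaces meet only along whole boundary curves. In particular,
\[
\chi(A(B')) \ge \chi(A(B)) - n(j),
\]
with equality only if $\hat Z_j = Z_j$. Summing over $j$ gives $\chi(F) \ge -\sum_j n(j)$. By (\ref{chieq}) this is an equality, so $\hat Z_j = Z_j$ for every $j$.

Thus, after isotopies, $F$ is assembled from the subsurfaces $Z_j \cup C_j$ in order, along essential curves. Every component of $Z_j$ has a frontier curve on the lower side of $\lambda$, where it is glued to an earlier subsurface, and one on the upper side, where it is glued to a later one. The collar of a sink is glued to an earlier subsurface and the collar of a source to a later one. Two collars are never glued together, since no component of $F$ is an annulus. Absorb each collar into the component of $Z_k$ to which it is glued, and straighten the remaining curves. The resulting tiles satisfy (S1)--(S4). They are unique, because the tiles labeled $j$ are the components of the difference between the geodesic subsurfaces determined by $A(B')$ and $A(B)$.
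\end{proof}

\begin{Lem}
\label{pathlem}
If $f$ and $f'$ are joined by a path of positively spanning functions, then any state of $f$ is related to any state of $f'$ by a sequence of exchanges.
\end{Lem}

\begin{proof}
For a fixed function, the state depends only on the order, by Lemma~\ref{witnesslem}. As $(s_j)$ follows a generic path in the box $\prod_j I_j(f)$, the order changes by transpositions of consecutive labels. Each of these alters only one initial segment, so it changes the state by an exchange. Thus all the states of one function are related.

If we fix the values $s_j$ and the sheets and perturb $f$ slightly, the witnesses remain witnesses and the levels $f^{-1}(s_j)$ move by an isotopy in the complement of the sheets. So a state of $f$ is also a state of every nearby function. The lemma follows by compactness.
\end{proof}

\section{The invariant}
\label{invsect}

The order of every state extends $\prec$. Indeed, the component of $F$ coming from a chain $a \prec b \prec c$ is a pair of pants, so it is a single tile labeled $b$, and (S3) gives $a < b < c$. Any two comparable labels belong to such a chain.

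By (S1) and (S4), the tile containing $\partial \beta_i$ is a pair of pants. Its union with $\beta_i$ is an annulus in $F_i^\circ$, which we call the \textit{bead annulus}.

\begin{Def}
A state is \textit{standard} if, for $i = 1,2$, collapsing the bead annulus to a circle gives a decomposition of $F_i^\circ$ that is isotopic in $F_i^\circ$ to the decomposition into model tiles.
\end{Def}

Let $\tilde K$ be the universal cover of $K$, with a lift $\tilde o$ of $o$. It induces regular covers $\tilde R_i \to R_i$ and $\tilde F_i^\circ \to F_i^\circ$ with deck group $G$. Model tiles lift homeomorphically, and the circles of distinct edges of $\tilde R_i$ are not homotopic in $\tilde F_i^\circ$. Let $\tilde \beta_i$ be the lift of $\beta_i$ that corresponds to $\tilde o$.

In a standard state, the lift of the bead annulus containing $\tilde \beta_i$ is homotopic to the circle of a unique edge $\eta_i$ of $\tilde R_i$. Let $\sigma_1$ be the set of vertices $v$ of $\tilde K$ such that some directed path in $\tilde R_1$ starts with $\eta_1$ and ends at $\hat v_1$. Let $\sigma_2$ be the set of vertices $w$ such that some directed path in $\tilde R_2$ starts at $\hat w_2$ and ends with $\eta_2$. Each $\sigma_i$ is a single vertex or the two ends of an edge of $\tilde K$.

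\begin{Lem}
\label{closelem}
In a standard state, there is a unique $\iota \in G$ such that $\sigma_1 \cup \iota \sigma_2$ spans a simplex of $\tilde K$.
\end{Lem}

\begin{proof}
Let $v$ and $w$ be the images in $K$ of vertices of $\sigma_1$ and $\sigma_2$. The two neighbors of the tile containing $\partial \beta_i$ carry the labels of the ends of $\eta_i$, and by (S4) the label $*$ lies between them. Since the order extends $\prec$, we get $\hat w_2 < * < \hat v_1$. By (\ref{closeeq}), $v$ and $w$ are close. So the images of $\sigma_1$ and $\sigma_2$ together span a simplex of $K$. The lift of this simplex containing $\sigma_1$ contains exactly one translate of $\sigma_2$.
\end{proof}

We call $\iota$ the \textit{invariant} of the state.

\begin{Lem}
\label{exchangelem}
A state that differs from a standard state by an exchange is standard and has the same invariant.
\end{Lem}

\begin{proof}
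Suppose that $j$ and $k$ are exchanged. The union of the tiles with these two labels does not change. If a component of this union is a single tile before the exchange, then by (S1) and (S2) it is a single tile with the same label afterwards.

Suppose that a component $U \subset F_i^\circ$ contains more than one tile. No two active circles in this component of $F$ have the same label, so both before and after the exchange $U$ consists of one tile labeled $j$ and one labeled $k$. If neither label is $*$, then $j$ and $k$ are the ends of an edge of $R_i$. They are then comparable under $\prec$ and cannot be exchanged. So we may assume that $j = *$ and that $k$ is an active vertex of $R_i$. In particular, the tiles change for at most one value of $i$.

The surface $U \cup \beta_i$ is isotopic to the model tile of $k$, which is planar. The new bead annulus has connected complement in it, so it is a collar of a boundary curve. By (S1), this curve is not the active circle labeled $k$. Hence the new state is standard. The old and new lifted bead annuli lie in the same lift of $U \cup \beta_i$, so the new edge $\eta'_i$ shares a vertex with $\eta_i$.

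It follows from the definition of $R_i$ that $\sigma_i \cup \sigma'_i$ is contained in an edge of $\tilde K$. Together with Lemma~\ref{closelem} for the two states, this shows that the images in $K$ of all the vertices of $\sigma_1 \cup \sigma_2 \cup \sigma'_i$ are pairwise close, and so span a simplex. Lifting this one simplex computes both invariants, which are therefore equal.
\end{proof}

\begin{Lem}
\label{valuelem}
For $\omega \in \pi_1(\Gamma,o)$, the function $f_0 \circ \Psi_\omega^{-1}$ spans positively and has a standard state whose invariant is the image $[\omega]$ of $\omega$ in $G$.
\end{Lem}

\begin{proof}
This function agrees with $f_0$ on the blocks, so it spans positively and we may take $s_j = x_j$. The levels of $f_0$ that miss the blocks are unions of incompressible vertical tori, so for $f_0$ the subsurfaces $A(B)$ are sublevel sets of $\bar f$. The corresponding state is standard, with $\sigma_1 = \sigma_2 = \{\tilde o\}$.

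The state of $f_0 \circ \Psi_\omega^{-1}$ is the image of this one under the inverse of the map that pushes $\beta_1$ around $\omega$. That map is isotopic to the identity in $F^\circ$, so the state is standard. Lifting the isotopy, we get a lift of the inverse that is isotopic to the identity of $\tilde F_1^\circ$ and takes $[\omega] \tilde \beta_1$ to $\tilde \beta_1$. Hence $\sigma_1 = \{[\omega] \tilde o\}$, while $\sigma_2$ is still $\{\tilde o\}$.
\end{proof}

\section{The proofs of Theorems~\ref{mainthm1} and~\ref{mainthm2}}
\label{proofsect}

\begin{proof}[Proof of Theorem~\ref{mainthm1}]
By Lemma~\ref{leanlem}, $M$ has Heegaard genus $g$, so $\Sigma$ has minimal genus. Choose loops $\omega_k$ in $\Gamma$ representing the generators $a_k$, and let $\psi_k = \Psi_{\omega_k}$. We must show that $\Psi_\omega(\Sigma)$ is isotopic to $\Sigma$ if and only if $[\omega] = 1$. One direction is Lemma~\ref{isotopylem}.

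Suppose that $\Psi_\omega(\Sigma)$ is isotopic to $\Sigma$, and put $f_\omega = f_0 \circ \Psi_\omega^{-1}$. By Lemma~\ref{morselem}, there is a path in $\mF$ from $f_0$ to $f_\omega$ or to $-f_\omega$, according to whether the isotopy preserves sides. By Lemma~\ref{spanlem} we may assume that the path consists of spanning functions. They all span positively, so the path cannot end at $-f_\omega$. By Lemma~\ref{pathlem}, the states of $f_0$ and $f_\omega$ found in Lemma~\ref{valuelem} are related by exchanges. Their invariants are $1$ and $[\omega]$, so $[\omega] = 1$ by Lemma~\ref{exchangelem}.

For the case with boundary, let $U \subset X_\top$ be a superlevel set of $f_0$ that contains the maximum and exactly one index-two point. It is a solid torus; let $M'$ be its exterior. The restriction of $f_0$ defines a genus $g$ Heegaard surface $\Sigma'$ of $M'$, which is isotopic in $M$ to $\Sigma$. Every Heegaard surface of $M'$ is one of $M$, so $\Sigma'$ has minimal genus. If $M'$ were reducible, it would be the connected sum of $M$ and a knot exterior, and would have genus greater than $g$~\cite{haken}. So $M'$ is irreducible. The maps $\Psi_\omega$ restrict to $M'$. If $[\omega] = 1$, the path in Lemma~\ref{isotopylem} restricts to a path of Morse functions on $M'$, so $\Psi_\omega(\Sigma')$ is isotopic to $\Sigma'$. Conversely, surfaces that are isotopic in $M'$ are isotopic in $M$.
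\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm2}]
Apply Theorem~\ref{mainthm1} to a finitely presented group with unsolvable word problem~\cite{novikov, boone}. Fix a triangulation of $M$, and represent surfaces as subcomplexes of its rational subdivisions. Replace $\Sigma$ and the $\psi_k$ by piecewise linear representatives. This is a finite amount of data, from which we can compute the surface $w(\psi_1,\dots,\psi_r)(\Sigma)$ for any word $w$. An algorithm for (1) would therefore solve the word problem.

If two surfaces are isotopic, an exhaustive search will eventually find a piecewise linear isotopy between them. Given a list as in (2), we could thus find the entry isotopic to any given genus $g$ Heegaard surface. Comparing entries would give an algorithm for (1). Finally, two genus $g$ splittings have stable genus $g$ exactly when they are isotopic, so an algorithm for (3) would also give one for (1).
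\end{proof}

\begin{thebibliography}{99}

\bibitem{bdt}
D.~Bachman and R.~Derby-Talbot, \emph{Non-isotopic Heegaard splittings of Seifert fibered spaces}, with an appendix by R.~Weidmann, Algebr. Geom. Topol. \textbf{6} (2006), 351--372.

\bibitem{bty}
R.~Blair, M.~Tomova and M.~Yoshizawa, \emph{High distance bridge surfaces}, Algebr. Geom. Topol. \textbf{13} (2013), 2925--2946.

\bibitem{boone}
W.~Boone, \emph{The word problem}, Ann. of Math. \textbf{70} (1959), 207--265.

\bibitem{cg}
A.~Casson and C.~Gordon, \emph{Reducing Heegaard splittings}, Topology Appl. \textbf{27} (1987), 275--283.

\bibitem{cerf}
J.~Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4 = 0)$}, Lecture Notes in Math. 53, Springer, 1968.

\bibitem{cgk}
T.~H.~Colding, D.~Gabai and D.~Ketover, \emph{On the classification of Heegaard splittings}, Duke Math. J. \textbf{167} (2018), 2833--2856; arXiv:1509.05945.

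\bibitem{cgk:survey}
T.~H.~Colding, D.~Gabai and D.~Ketover, \emph{Geometric methods in Heegaard theory}, arXiv:2002.00445.

\bibitem{flp}
A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67} (1979).

\bibitem{haken}
W.~Haken, \emph{Some results on surfaces in 3-manifolds}, Studies in Modern Topology, Math. Assoc. Amer., 1968, 39--98.

\bibitem{hempel}
J.~Hempel, \emph{3-manifolds as viewed from the curve complex}, Topology \textbf{40} (2001), 631--657.

\bibitem{jaco}
W.~Jaco, \emph{Lectures on three-manifold topology}, CBMS Regional Conference Series in Math. 43, Amer. Math. Soc., 1980.

\bibitem{johannson}
K.~Johannson, \emph{Heegaard surfaces in Haken 3-manifolds}, Bull. Amer. Math. Soc. \textbf{23} (1990), 91--98.

\bibitem{johnson}
J.~Johnson, \emph{Calculating isotopy classes of Heegaard splittings}, preprint (2010), arXiv:1004.4669.

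\bibitem{johnson:stable}
J.~Johnson, \emph{Bounding the stable genera of Heegaard splittings from below}, J. Topol. \textbf{3} (2010), 668--690; arXiv:0807.2866.

\bibitem{jmm}
J.~Johnson, Y.~Minsky and Y.~Moriah, \emph{Heegaard splittings with large subsurface distances}, Algebr. Geom. Topol. \textbf{10} (2010), 2251--2275.

\bibitem{lackenby}
M.~Lackenby, \emph{An algorithm to determine the Heegaard genus of simple 3-manifolds}, Algebr. Geom. Topol. \textbf{8} (2008), 911--934.

\bibitem{li}
T.~Li, \emph{An algorithm to determine the Heegaard genus of a 3-manifold}, Geom. Topol. \textbf{15} (2011), 1029--1106.

\bibitem{ms}
H.~Masur and S.~Schleimer, \emph{The geometry of the disk complex}, J. Amer. Math. Soc. \textbf{26} (2013), 1--62.

\bibitem{mihailova}
K.~A.~Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR \textbf{119} (1958), 1103--1105.

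\bibitem{milnor}
J.~Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton Univ. Press, 1965.

\bibitem{novikov}
P.~S.~Novikov, \emph{On the algorithmic unsolvability of the word problem in group theory}, Trudy Mat. Inst. Steklov. \textbf{44} (1955).

\bibitem{rs}
H.~Rubinstein and M.~Scharlemann, \emph{Comparing Heegaard splittings of non-Haken 3-manifolds}, Topology \textbf{35} (1996), 1005--1026.

\bibitem{ss}
M.~Scharlemann and J.~Schultens, \emph{Comparing Heegaard and JSJ structures of orientable 3-manifolds}, Trans. Amer. Math. Soc. \textbf{353} (2001), 557--584.

\bibitem{st}
M.~Scharlemann and A.~Thompson, \emph{Thin position for 3-manifolds}, Contemp. Math. \textbf{164} (1994), 231--238.

\bibitem{takao}
K.~Takao, \emph{Heegaard splittings and singularities of the product map of Morse functions}, Trans. Amer. Math. Soc. \textbf{366} (2014); arXiv:1205.1206.

\bibitem{wald}
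F.~Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. \textbf{87} (1968), 56--88.

\end{thebibliography}

\end{document}
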